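\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Disc}{Disc}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\epsilon}
\newcommand{\lm}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\sh}{\mathsf h}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title{Dispersive Whitham Hierarchies of Drinfeld--Sokolov Type and Their Central Invariants}
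\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve Dubrovin's problem on dispersive deformations of Whitham equations for the Drinfeld--Sokolov hierarchy of any simple Lie algebra and for any number of phases. The modulation equations exist to all orders, contain no small divisors, and are unique up to Miura type transformations. They are bihamiltonian. Their flat pencil comes from a Frobenius structure on a Hurwitz space of Weyl group covers, and the central invariant at a branch point is $1/48$ of the square length of its coroot. We also show that, locally, the modulated series are asymptotic to exact solutions.
\end{abstract}

\section{Introduction}

Suppose that a system of evolutionary PDEs
\[
\e u_t=\mathcal F(u,\e u_x,\e^2u_{xx},\dots)
\]
has a family of $m$-phase solutions $u=U_0(\theta+(kx+\omega t)/\e,\,v)$ with parameters $v=(v_1,\dots,v_N)$. Whitham's method \cite{Wh} describes their slow modulations by series
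\begin{equation}\label{ansatz}
u=U_0(S/\e,v)+\e\,U_1(S/\e,v,v_x)+\e^2U_2(S/\e,v,v_x,v_{xx})+\cdots,
\end{equation}
where $S$ and $v$ depend on $x,t$. At the leading order $v$ obeys a system of hydrodynamic type. For soliton equations this system is diagonalized by the branch points of the spectral curve \cite{FFM,Kr} and inherits the Hamiltonian structures \cite{DN}. For the Gelfand--Dickey hierarchies it is governed by a Frobenius structure on a Hurwitz space \cite{D92,D96}.

The higher terms of \eqref{ansatz} add dispersion to the Whitham equations \cite{AB}. The result has the form studied in \cite{DZ,DLZ06,CPS}, where semisimple bihamiltonian structures are classified by a flat pencil of metrics and a collection of central invariants. B.~Dubrovin posed the problem of constructing these dispersive deformations, together with their bihamiltonian structures, for the Whitham systems of integrable hierarchies (see \cite{M1}). A complete answer should also give their invariants.

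For $m=0$ there is nothing to average. In this case Dubrovin, Liu and Zhang \cite{DLZ08} found the invariants for all untwisted Drinfeld--Sokolov hierarchies, type by type and with the help of a computer. For $m>0$, Maltsev \cite{M1} proposed a recursive scheme, assuming that the linear problems of all orders can be solved. In \cite{M2} he proved that each of the two brackets of KdV survives one-phase averaging to all orders. For $m\ge2$ the linear problems have small divisors, and the corrections are in general not of the form \eqref{ansatz}; see \cite{Dob} and the discussion in \cite{M2}. In type $A$, formal $\e$-deformations of finite-gap solutions are also produced by the non-perturbative topological recursion \cite{BE,ABDKS}. As far as we know, neither local modulation equations nor Poisson pencils have been derived from it.

Our main result is a solution of Dubrovin's problem for every simple Lie algebra $\g$ and every $m$. We construct the series \eqref{ansatz}, prove that it is unique, and give the modulation equations by the explicit recursion \eqref{whitham}. We show that they are bihamiltonian, with central invariants
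\[
c_i=\frac1{48}\la\al_i^\vee,\al_i^\vee\ra,\qquad i=1,\dots,N=\operatorname{rank}\g+2m,
\]
where $\al_i$ is the root whose reflection is the monodromy at the $i$-th branch point. Hence in types $A,D,E$ the hierarchy is still of topological type after averaging over any number of phases. The case $m=0$ gives a uniform proof of the formula of \cite{DLZ08}. Finally, we construct exact solutions with the asymptotics \eqref{ansatz}.

Several tools are borrowed. The abelianization of $G$-bundles is due to Donagi and Gaitsgory \cite{DG}; see \cite{BF} for its use in the Drinfeld--Sokolov theory and \cite{Kor} for the corresponding Riemann--Hilbert problem in type $A$. Gluing Airy models at the branch points is the method of Deift, Venakides and Zhou \cite{DVZ}. The operator \eqref{K} is modelled on the symplectic forms of Krichever and Phong \cite{KP}, and the reduction to a Virasoro bracket along each root goes back to Feigin and Frenkel \cite{FF}. What makes these tools work to all orders is that the slow dynamics can be constructed before the oscillations, by a recursion on the spectral curve. No linear equation on the torus of phases has to be solved.

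Sections \ref{s2} and \ref{s3} contain preliminaries, and Section \ref{s4} the statements. The modulation equations are constructed in Section \ref{s5} and their Poisson pencil in Section \ref{s6}. The formal solutions are treated in Section \ref{s7} and the exact ones in Section \ref{s8}.

\section{Poisson pencils and the Drinfeld--Sokolov hierarchies}\label{s2}

Let $M$ be a polydisc with coordinates $v_1,\dots,v_N$. We use differential polynomials in $v$ with holomorphic coefficients, graded by the number of derivatives, and write $\p=\p_x$, $\p_i=\p/\p v_i$. With $\deg\e=-1$, all functions below are homogeneous series of degree $0$, and all flows and Poisson operators have degree $1$. The linearization of $f$ is the row of operators $f_*=\bigl(\sum_r(\p f/\p v_i^{(r)})\p^r\bigr)_i$, so that the variational gradient is $\delta\!\int\! f\,dx=f_*^\dagger1$.

Consider a semisimple pencil $\Pi_2-\mu\Pi_1$ with canonical coordinates $v_i$. Setting $v_x=v_{xx}=\dots=0$ and replacing $\p$ by $\kappa$ turns it into its symbol
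\[
\kappa\bigl[\diag(f^i(v_i-\mu))+\e\kappa A(\mu)+\e^2\kappa^2A'(\mu)+\cdots\bigr],\qquad A^T=-A.
\]
The central invariants \cite{DLZ06} are defined by
\[
3(f^i)^2c_i=A'^{\,ii}(v_i)+\sum_{l\ne i}\frac{A^{li}(v_i)^2}{f^l(v_l-v_i)}.
\]
Taking a Schur complement, we see that the determinant of the symbol vanishes at
\begin{equation}\label{root}
\mu=v_i+3c_if^i\e^2\kappa^2+O(\e^3).
\end{equation}
Two pencils with the same leading terms and central invariants are Miura equivalent \cite{DLZ06}.

\begin{lem}[cf.\ \cite{Dor,SW}]\label{gauge}
Let $\Pi$ be a Poisson operator and $S$ the differential operator of a closed $2$-form. Then $(1+\e^2\Pi S)^{-1}\Pi$ is a Poisson operator with the same Casimirs.
\end{lem}
\begin{proof}
A skew-adjoint operator is Poisson if and only if its graph $\{(\Pi\xi,\xi)\}$ is closed under the Dorfman bracket \cite{Dor}. Since $S$ is closed, the map $(X,\xi)\mapsto(X,\xi+\e^2SX)$ preserves this bracket. It sends the graph of $\Pi$ to that of the new operator.
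\end{proof}

Let $\g=\bigoplus\g^s$ be a simple Lie algebra with its principal gradation. Denote by $n$ its rank, by $h$ its Coxeter number, by $G$ the adjoint group and by $\la\ ,\ \ra$ an invariant form. Let $\rho$ be the grading element, $\mathfrak b=\g^{\ge0}$ and $\mathfrak n=\g^{>0}$. Let $I\in\g^{-1}$ be principal nilpotent and $0\ne E_0\in\g^{h-1}$. Put
\[
\Lambda=I+\lm E_0=\Ad z^\rho\,(\Lambda_1z),\qquad \Lambda_1=I+E_0,\quad z^h=\lm,\quad \deg(\lm^r\g^s)=rh-s.
\]
By \cite{Kos} the centralizer $\ft$ of $\Lambda_1$ is a Cartan subalgebra, and $\sigma=e^{2\pi i\rho/h}$ acts on it as a Coxeter element. In particular $\sigma$ has no fixed vectors in $\ft$, and $\rho\perp\ft$. From now on roots, the Weyl group $W$ and the torus $T$ refer to $\ft$.

Choose a basis $\Lambda_jz^j$ $(j\in J)$ of the $\ft$-valued polynomials $f(z)$ for which $\Ad z^\rho f$ is a function of $\lm$, with $\Lambda_{j+h}=\Lambda_j$. Here $J$ consists of the positive integers congruent to the exponents modulo $h$, with multiplicities.

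The Lax operator is $\cL=D+\Lambda+q$, where $q$ is $\mathfrak b$-valued and $D$ is a derivation, usually $\e\p_x$. The fields $u=(u^1,\dots,u^n)$ generate its invariants under the gauge group $\exp\mathfrak n$. We recall three facts from \cite{DS}; the signs of the brackets are those of \cite{DLZ08}.

\begin{itemize}
\item[(DS1)] There is a series $Y=\Phi z^\rho$, with $\log\Phi\in\g((\lm^{-1}))$ of negative degree, such that $Y^{-1}\cL Y=D+p$ and $p=\Lambda_1z+O(1/z)$ is $\ft$-valued. It is unique up to right $T$-valued factors, and its coefficients can be chosen to be differential polynomials in $q$. The elements commuting with $\cL$ are the $YfY^{-1}$ with $\ft$-valued $f$ and $Df=0$.
\item[(DS2)] The $j$-th equation of the hierarchy,
\begin{equation}\label{ds}
D_ju=\mathcal F_j(u,Du,D^2u,\dots),\qquad D_1=D,
\end{equation}
holds if and only if $[D_j+L_j,\cL]=0$ for some $L_j\in\g[\lm]$ with $\deg(L_j-Y\Lambda_jz^jY^{-1})<0$. In the canonical gauge the $L_j$ are differential polynomials in $u$, and on solutions the operators $D_j+L_j$ commute.
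\item[(DS3)] Put
\begin{equation}\label{dens}
\sh_j=-[z^0]\la p,\Lambda_jz^j\ra,\qquad H_j=\int\sh_j\,dx,
\end{equation}
and $H_j=0$ for $j<0$. The $H_j$ are conserved. The $j$-th flow is $\Pi_2\delta H_j$, and $\Pi_1\delta H_j=\Pi_2\delta H_{j-h}$, where $\Pi_2-\mu\Pi_1$ is the Drinfeld--Sokolov pencil.
\end{itemize}

\section{Finite-gap solutions}\label{s3}

For an operator $\cL=\p_x+\Lambda+q(x)$ let $\fc$ be the space of polynomials $A(x,\lm)\in\g[\lm]$ commuting with $\cL$. Let $\Disc A$ be the product of all roots evaluated on the semisimple part of $A$. It is a polynomial in $\lm$ independent of $x$.

\begin{defn}\label{fg}
The operator $\cL$ is {\rm simple finite-gap} if for every $\lm_0\in\C$ there is $A\in\fc$ such that $\Disc A$ has at most a simple zero at $\lm_0$.
\end{defn}

This is the usual requirement that the spectral curve be smooth, with simple branching over $\C$. We recall the description of these operators in a form suited to our purpose.

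Take distinct points $v_1,\dots,v_N\in\C$ and disjoint paths joining them to a large positive value of $\lm$. Multivalued functions are continued to $v_i$ along these paths, and we write $\zeta=\lm-v_i$ there. Attach to $v_i$ a root $\al_i$, its reflection $s_i$ and an $sl_2$-triple $e_i,\al_i^\vee,f_i$. Let $C_i$ be the image of $\frac1{\sqrt2}\bigl(\begin{smallmatrix}1&-1\\1&1\end{smallmatrix}\bigr)\in SL_2$ in $G$. Then
\begin{equation}\label{cayley}
\Ad(\zeta^{\al_i^\vee/4}C_i)\,(\zeta^{1/2}\al_i^\vee)=f_i+\zeta e_i .
\end{equation}
A {\it frame} with data $(\theta,v)$, $\theta\in\C^N$, is a multivalued holomorphic map $Y:\C\setminus\{v_i\}\to G$ such that
\begin{align}
Y&=\Phi_\infty z^\rho&&\text{near }\infty,\qquad \Phi_\infty(\infty)\in\exp\mathfrak n,\label{finf}\\
Y&=\Phi_i\,\zeta^{\al_i^\vee/4}C_i\,e^{\theta_i\al_i^\vee/2}&&\text{near }v_i,\label{fi}
\end{align}
with $\Phi_\infty$ and $\Phi_i$ holomorphic at these points. Its monodromy is right multiplication by constant elements of the normalizer of $T$. By Liouville's theorem the data determine $Y$ up to a left factor in $\exp\mathfrak n$.

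Suppose that a frame with $\theta=0$ is given. The reflections $s_i$ define a Galois cover $\Sigma$ of the $\lm$-sphere with Coxeter monodromy at infinity. An {\it integral} is a multivalued $\ft$-valued meromorphic function $\phi$ on $\Sigma$ with monodromy
\[
\phi\mapsto s_i\phi+k_i\al_i^\vee\ \text{ around }v_i,\qquad \phi\mapsto\Ad\sigma^{-1}\phi\ \text{ around }\infty .
\]
We call $\per\phi=(k_1,\dots,k_N)$ its {\it periods}. Near $v_i$ we write
\begin{equation}\label{local}
\phi=\tfrac12k_i\al_i^\vee+\phi^{[i]},\qquad \phi^{[i]}=P\al_i^\vee+b,
\end{equation}
where $b\in\ker\al_i$ is single valued and $P$ is odd in $\zeta^{1/2}$. If $\phi$ has no poles, multiplication of a frame by $e^\phi$ adds $\per\phi$ to $\theta$, by \eqref{cayley}.

The two monodromy conditions are compatible when $\per\phi$ lies in a rational subspace $\mathcal H\subset\C^N$ of codimension $n$. Since $\sigma$ has no fixed vectors, $\phi\mapsto d\phi$ is a bijection onto the equivariant differentials without residues. It identifies $\mathcal H$ with the invariant part of $H^1(\Sigma,\ft)$. Thus $\mathcal H$ is symplectic, $N=n+2m$, and the periods of integrals without poles form a Lagrangian subspace.

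Fix a rational Lagrangian subspace $\cA\subset\mathcal H$, and call $\phi$ {\it normalized} if $\per\phi\in\cA$. Riemann's bilinear relations give the following.
\begin{itemize}
\item[(R1)] The periods of integrals without poles form a complement to $\cA$. Hence there is exactly one normalized integral with any prescribed equivariant principal parts. It depends holomorphically on $v$.
\item[(R2)] The sum of the residues of $\la\phi,d\psi\ra$ is a fixed nonzero multiple of the symplectic product of $\per\phi$ and $\per\psi$. It vanishes for normalized integrals.
\end{itemize}

\begin{lem}\label{frame}
For a simple finite-gap operator and fixed $x$ there is a frame with $Y^{-1}\fc Y\subset\ft$. Suppose that the operator and the elements $A$ of Definition \ref{fg} are deformed, either holomorphically or over $\C[\tau]/(\tau^2)$. Then any such frame with $\theta\in\cA$ deforms with them, keeping $\theta\in\cA$.
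\end{lem}
\begin{proof}
By (DS1), $\fc$ is commutative. Outside the common zeros $v_i$ of the discriminants it lies in a unique Cartan subalgebra, which depends rationally on $\lm$. So diagonalizing maps $Y$ exist locally. Let $a(Y)$ be the $\ft$-component of $Y^{-1}dY$. As $a(Ye^\phi)=a(Y)+d\phi$, there is a multivalued diagonalizing $Y$ with $a(Y)=0$, unique up to a constant factor normalizing $T$. We check that it can be chosen to be a frame.

By (DS1) our Cartan subalgebra, conjugated by $z^{-\rho}$, tends to $\ft$ as $z\to\infty$. It is therefore diagonalized by a convergent series $z^\rho(1+O(1/z))$. For such a series $a$ is holomorphic at $z=\infty$, because $\rho\perp\ft$. So there is exactly one series of this form with $a(Y)=0$. By uniqueness its monodromy is $\sigma$, which gives \eqref{finf}.

Let $\Disc A$ have a simple zero at $v_i$. The discriminant on $\ft/W$ is singular wherever two non-proportional roots vanish. So the centralizer of the semisimple part of $A(v_i)$ is conjugate to $\ft+sl_2(\al)$ for a root $\al$. By the implicit function theorem $A(\lm)$ is holomorphically conjugate to a curve in this subalgebra. The determinant of its $sl_2$-component has a simple zero, so this component has a cyclic vector at $v_i$. Hence $A$ is holomorphically conjugate to $b+f+g(\lm)e$, where $b\in\ker\al$ and $g$ has a simple zero. This is diagonalized by $g^{\al^\vee/4}C$, which has the form \eqref{fi}. By \eqref{cayley} and $\la\al^\vee,e+f\ra=0$, for any $Y$ of the form \eqref{fi} the differential $a(Y)$ is holomorphic in $\zeta^{1/2}$. Multiplying by the exponential of its primitive preserves the form \eqref{fi}, and a constant factor only changes the triple. This proves existence.

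The same computation shows that every diagonalizing frame is the one just found times $e^\phi$, where $\phi$ has no poles. All steps are holomorphic in parameters and remain valid over $\C[\tau]/(\tau^2)$. In the deformed frame $\theta\in\mathcal H$, since the monodromy at infinity is still $\sigma$. By (R1) there is a unique deformation of $\phi$ which brings $\theta$ into $\cA$.
\end{proof}

Now let $v$ vary in a small polydisc $M$, which is a chart of the Hurwitz space of the covers $\Sigma$, and let $\theta$ vary in $\cA$. Conditions \eqref{finf}, \eqref{fi} define a holomorphic family of $G$-bundles on the sphere, and frames are their trivializations. A bundle $E$ is trivial if and only if $H^1(\operatorname{ad}E(-1))=0$. Hence the frame $Y_0(\theta,v)$ with $\Phi_\infty(\infty)=1$ exists and is holomorphic on the complement $\cU\subset\cA\times M$ of a proper analytic subset. It is periodic with respect to the lattice $\Gamma=\cA\cap(2\pi i\mathbb Z)^N$ of rank $m$, because $e^{\pi i\al_i^\vee}$ can be absorbed in $\Phi_i$.

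Let $\Omega^0_j=\Lambda_jz^j+O(1/z)$ be the normalized integral without other poles. Put $\omega_j^0=\per\Omega_j^0$ and $p^0=\Omega_1^0$. The vectors $\omega_j^0$ span $\cA$: by (R2), an integral without poles whose periods are orthogonal to all of them has zero expansion at infinity. The operators
\begin{equation}\label{lax0}
\omega_j^0\cdot\p_\theta+L_j:=Y_0\,(\omega_j^0\cdot\p_\theta+\Omega_j^0)\,Y_0^{-1}
\end{equation}
satisfy the conditions of (DS2); this is the case $\e=0$ of Proposition \ref{exist} below. We obtain the $m$-phase solutions
\[
u=U_0\Bigl(\theta+\e^{-1}\sum\omega_j^0t_j,\ v\Bigr),\qquad t_1=x .
\]
They are simple finite-gap. Indeed, $Y_0fY_0^{-1}\in\fc$ for every integral $f$ with zero periods and no finite poles, and such an $f$ can have any equivariant $1$-jet at a given point of the affine curve $\Sigma\setminus\lm^{-1}(\infty)$.

There are families with arbitrarily many phases for every $\g$. For $r\ge2$ a generic polynomial $A=\lm^r\Lambda+(\text{terms of lower degree})$ has a discriminant with $n(rh+1)$ simple zeros, and the proof of Lemma \ref{frame} attaches a frame to it.

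\begin{lem}\label{rigid}
Let $u$ satisfy \eqref{ds} for a set of indices containing $1$. Suppose that the operators $D_j+L_j$ commute with elements $A$ as in Definition \ref{fg}. Let $Y$ be a diagonalizing frame with data $(\theta,v)$, $\theta\in\cA$. Then
\[
D_jv=0,\qquad D_j\theta=\omega_j^0(v),\qquad u=U_0(\theta,v).
\]
This also holds over $\C[\tau]/(\tau^2)$.
\end{lem}
\begin{proof}
Since $D_j\Disc A=0$, we have $D_jv=0$. The operator $Y^{-1}(D_j+L_j)Y=D_j+\Omega$ commutes with a regular element of $\ft$, so $\Omega$ is $\ft$-valued. By \eqref{fi} and \eqref{cayley} it is an integral with periods $D_j\theta$ and no finite poles. By \eqref{finf} and (DS2) it equals $\Lambda_jz^j+O(1/z)$. Hence $\Omega=\Omega_j^0$, and we recover \eqref{lax0}.
\end{proof}

In particular, every simple finite-gap operator belongs to one of our families.

Write the component $P$ of $p^0$ at $v_i$ as $P_i^0=a_i(v)\zeta^{1/2}+\cdots$. Then $\p_ip^0$ is the normalized integral whose only principal part is $-\frac12a_i\zeta^{-1/2}\al_i^\vee$. The function $a_i$ is not identically zero. Otherwise $p^0$ would not depend on $v_i$, so $P_i^0$ would vanish identically, contrary to the regularity of $\Lambda_1$. We assume from now on that no $a_i$ vanishes on $M$, and put
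\begin{equation}\label{eta}
\eta_i=\tfrac14\la\al_i^\vee,\al_i^\vee\ra\,a_i^2 .
\end{equation}
The integrals $\p_ip^0$ are then linearly independent.

\section{Formulation of Main Results}\label{s4}

\begin{defn}
A {\rm modulation} of the family $U_0$ consists of evolutionary flows $X_j$ on $M$ $(j\in J,\ X_1=\p)$, of $\cA$-valued series $\omega_j=\omega_j^0+O(\e)$ with $X_j\omega_1=\p\omega_j$, and of a series $U=U_0+\e U_1+\cdots$ of differential polynomials in $v$ with coefficients $\Gamma$-periodic in $\theta$. It is required that $U$ satisfy all equations \eqref{ds} with
\[
D_j=\e X_j+\omega_j\cdot\p_\theta .
\]
Two modulations are {\rm equivalent} if they are related by a substitution $v\mapsto v+O(\e)$, $\theta\mapsto\theta+O(\e)$ whose correction terms are differential polynomials in $v$.
\end{defn}

Thus, if $v_{t_j}=X_jv$ and $S_{t_j}=\omega_j$, then $U$ evaluated at $\theta=\theta^0+S/\e$ is a formal solution of the form \eqref{ansatz}. Let $\Gamma_{\mathbb R}$ be the real span of $\Gamma$. We call the family {\it regular} if $(\theta^0+\Gamma_{\mathbb R})\times M\subset\cU$ for some $\theta^0$. This is the usual assumption in Whitham theory that the waves have no singularities on a real torus $\mathbb T=(\theta^0+\Gamma_{\mathbb R})/\Gamma$.

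\begin{theorem}\label{thA}
{\rm(i)} The family $U_0$ has a modulation all of whose coefficients are holomorphic on the whole of $\cU$. Its flows are given by \eqref{whitham}; they commute and are even in $\e$. The densities \eqref{dens} take the form
\begin{equation}\label{aver}
\sh_j[U]=\bar\sh_j+D\varphi_j,
\end{equation}
where $\bar\sh_j$ is independent of $\theta$ and $\varphi_j$ is periodic.

{\rm(ii)} If the family is regular, every modulation with coefficients holomorphic near $\mathbb T\times M$ is equivalent to this one.
\end{theorem}

By \eqref{aver}, the functionals $\bar H_j=\int\bar\sh_j\,dx$ are the Hamiltonians of the original hierarchy averaged over the phases.

\begin{theorem}\label{thB}
{\rm(i)} There is a unique pair of operators $\Pi_1,\Pi_2$ on $M$ such that
\begin{equation}\label{lenard}
X_j=\Pi_2\delta\bar H_j,\qquad \Pi_1\delta\bar H_j=\Pi_2\delta\bar H_{j-h},\qquad j\in J .
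\end{equation}
They form a semisimple Poisson pencil whose canonical coordinates are the branch points $v_i$.

{\rm(ii)} Its leading term is the flat pencil of a Frobenius structure on $M$ of charge $1-2/h$, with metric $\sum\eta_i\,dv_i^2$, idempotents $\p_i$ and Euler field $\sum v_i\p_i$.

{\rm(iii)} Its central invariants are
\[
c_i=\frac1{48}\la\al_i^\vee,\al_i^\vee\ra,\qquad i=1,\dots,N .
\]
\end{theorem}

For $\g=sl_{n+1}$ the Frobenius manifold is the one constructed in \cite{D92,D96} on the space of genus $m$ curves with a function having a single pole of order $n+1$.

\begin{cor}\label{cor}
{\rm(i)} If $\g$ is simply laced and $\la\al^\vee,\al^\vee\ra=2$, the averaged pencil is Miura equivalent to the Dubrovin--Zhang pencil of $M$, for every $m$.

{\rm(ii)} For every $\g$, the central invariants of the Drinfeld--Sokolov pencil itself are the numbers $\frac1{48}\la\al^\vee,\al^\vee\ra$, where $\al$ runs over the simple roots.
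\end{cor}

Part (ii) is the theorem of \cite{DLZ08}. Our last result concerns exact, complex valued solutions. We keep finitely many times $t=(t_1=x,\dots)$.

\begin{theorem}\label{thC}
Let the family be regular. Let $v=v^{[0]}(t)+\e^2v^{[1]}(t)+\cdots$ be a formal solution of $v_{t_j}=X_jv$ with coefficients analytic in a common neighbourhood of $t=0$, and put $S=\int_0^t\sum\omega_jdt_j$. Assume that $\p_xv_i^{[0]}(0)\ne0$ for all $i$, and that $\omega_j^0(v^{[0]}(t))\in\Gamma_{\mathbb R}$ for real $t$. Then there is a real neighbourhood of $t=0$ with the following property. For every $k$ and all small $\e>0$, the equations \eqref{ds} with $D_j=\e\p_{t_j}$ have a smooth solution in this neighbourhood such that
\[
u=U(\theta^0+S/\e,\,v,\,v_x,\dots;\e)+O(\e^k)
\]
uniformly, the series being truncated at a sufficiently high order.
\end{theorem}

The condition on $\omega_j^0$ says that the wave numbers and the frequencies are real.

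\section{The deformed Whitham hierarchy}\label{s5}

Derivatives with respect to $x$ and $v$ are taken at fixed $\lm$, and ``holomorphic'' refers to each coefficient of a series in $\e$. For a series $P=P_i^0+O(\e)$ put
\begin{equation}\label{miura}
\ell=\log P,\qquad y=P-\frac\e2\ell_x,\qquad Q=y^2+\e y_x=P^2+\e^2\Bigl(\frac{\ell_x^2}4-\frac{\ell_{xx}}2\Bigr).
\end{equation}
We shall use the factorization
\begin{equation}\label{vir}
\mathcal D:=(2y+\e\p)\,\p\,(2y-\e\p)=4Q\p+2Q_x-\e^2\p^3 .
\end{equation}
If a variation of $P$ has the form $\dot P=(BP)_x$, then $\dot\ell=B_x+B\ell_x$ and $\dot y=\frac12\p(2y-\e\p)B$. Therefore
\begin{equation}\label{var}
\dot P=(BP)_x\quad\Longrightarrow\quad\dot Q=\tfrac12\mathcal DB .
\end{equation}

\begin{lem}\label{pOm}
There are unique series of normalized integrals $p=p^0+O(\e^2)$ and $\Omega_j=\Omega_j^0+O(\e^2)$, with corrections vanishing at infinity and having poles only at the $v_i$, such that for every $i$
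\[
p^{[i]}=P_i\al_i^\vee+b_i,\qquad \Omega_j^{[i]}=B_{ij}P_i\al_i^\vee+b_{ij},
\]
where $b_i$, $b_{ij}$, $B_{ij}$ and $Q_i=Q[P_i]$ are holomorphic at $\lm=v_i$, and $Q_i(v_i)=0$.
\end{lem}
\begin{proof}
Let $P_i^r$ be the coefficient of $\e^{2r}$ in $P_i$. The corresponding coefficient of $Q_i$ is $2P_i^0P_i^r$ plus a meromorphic function of $\zeta$ built from the lower terms. It lies in $\zeta\,\C\{\zeta\}$ for exactly one choice of the principal part of $P_i^r$. These principal parts determine the next term of $p$ by (R1). In the same way, the holomorphy of $B_{ij}$ fixes the principal parts of the next term of $\Omega_j$.
\end{proof}

All coefficients are differential polynomials in $v$ of the right degree, and $\Omega_1=p$. Put $\omega_j=\per\Omega_j$, and define $\bar\sh_j$ by formula \eqref{dens} with this $p$. The {\it deformed Whitham hierarchy} is
\begin{equation}\label{whitham}
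X_jv_i=\Bigl(B_{ij}\,v_{i,x}+\frac{\e^2}2\,\frac{\p^3B_{ij}}{\p_\lm Q_i}\Bigr)\Big|_{\lm=v_i}.
\end{equation}
For instance, if $\g=sl_2$ and $m=0$, then $Q=\lm-v$ and $B_{13}=\lm+v/2$, and \eqref{whitham} is the KdV equation $v_t=\frac32vv_x+\frac{\e^2}4v_{xxx}$.

\begin{prop}\label{flows}
One has $X_jp=\p\Omega_j$, $X_j\Omega_l=X_l\Omega_j$ and $[X_j,X_l]=0$.
\end{prop}
\begin{proof}
Differentiating $Q_i(v_i)=0$, we see that \eqref{whitham} says that the holomorphic function $X_jQ_i-\frac12\mathcal D_iB_{ij}$ vanishes at $v_i$. By \eqref{var} this function is the variation of $Q_i$ along $X_jP_i-\p(B_{ij}P_i)$. Let $\phi$ be the lowest nonzero coefficient of $X_jp-\p\Omega_j$, with local components $P$ and $b$. Then $2P_i^0P\in\zeta\,\C\{\zeta\}$ and $b$ is holomorphic. So $\phi$ is a normalized integral without poles, and $\phi=0$.

Next, the component of $X_j\Omega_l-X_l\Omega_j$ along $\al_i^\vee$ is
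\[
(X_jB_{il}-X_lB_{ij}+B_{il}\p B_{ij}-B_{ij}\p B_{il})\,P_i .
\]
Again the lowest coefficient has no poles, so the series vanishes. Hence $[X_j,X_l]p=0$. As the $\p_ip^0$ are independent, $[X_j,X_l]=0$.
\end{proof}

Taking periods we get $X_j\omega_l=X_l\omega_j$. At $\e=0$ the equations $X_jp=\p\Omega_j$ are the Whitham equations in the form of \cite{FFM,Kr}.

\section{The Poisson pencil and its invariants}\label{s6}

We construct a Poisson operator $\Pi_\mu$ for each $\mu$ separately, and then prove by Liouville's theorem that it is linear in $\mu$.

Shrinking $M$, choose fixed disjoint discs $\Delta_i$ such that $v_i$ stays near the centre of $\Delta_i$ and is the only zero of $P_i^0$ in its closure. Let $\cI$ be the space of normalized integrals that are defined and holomorphic outside the concentric discs of half the radius, and vanish at infinity. This space does not depend on $v$. Put
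\[
\beta_\mu(\phi,\psi)=\sum_i\frac1{2\pi i}\oint_{\p\Delta_i}\la\phi^{[i]},\psi^{[i]}\ra\,\frac{d\lm}{\mu-\lm}.
\]
The product $\la(\p_jp^0)^{[i]},(\p_lp^0)^{[i]}\ra$ has a pole only if $i=j=l$. This pole is simple, with residue $\eta_i$. So for $\mu$ outside the discs
\begin{equation}\label{gram}
\beta_\mu(\p_jp^0,\p_lp^0)=\frac{\eta_j\,\delta_{jl}}{\mu-v_j}.
\end{equation}

\begin{lem}\label{rank}
For $\mu$ outside the discs, $\beta_\mu$ has rank $N$ on $\cI$. Its kernel is contained in $\cI_1=\{\phi:\per\phi=0,\ \phi(\mu)=0\}$, and $\per\cI=\cA$.
\end{lem}
\begin{proof}
If $\phi$ and $\psi$ have zero periods, then $\la\phi,\psi\ra$ is single valued, and Cauchy's formula gives $\beta_\mu(\phi,\psi)=\la\phi(\mu),\psi(\mu)\ra$. Let $m'=\dim\per\cI\le m$. For $\phi\in\cI_1$ the form $\beta_\mu(\phi,\psi)$ depends only on $\per\psi$. So the kernel contains a subspace of $\cI_1$ whose codimension in $\cI$ is at most $n+2m'\le N$. By \eqref{gram} the rank is at least $N$, and all assertions follow.
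\end{proof}

Write $\beta_\mu(\phi,\psi)=\sum_{a=1}^Nw^a(\phi)w^a(\psi)$. Let $p^{\rm ref}$ be the value of $p^0$ at a fixed point of $M$, and put $w=w(p-p^{\rm ref})$. By \eqref{gram}, $v\mapsto w$ is locally a Miura type transformation. Hence
\[
\Pi^\circ_\mu=-w_*^{-1}\,\p\,(w_*^\dagger)^{-1}
\]
is a Poisson operator with Casimirs $\int w^adx$. The operator
\[
S_\mu=\sum_i\frac{\la\al_i^\vee,\al_i^\vee\ra}4\,\frac1{2\pi i}\oint_{\p\Delta_i}\ell_{i*}^\dagger\,\p\,\ell_{i*}\,\frac{d\lm}{\mu-\lm},\qquad \ell_i=\log P_i,
\]
defines a closed $2$-form, since $\ell_*^\dagger\p\,\ell_*$ is the pull-back of a constant one. By Lemma \ref{gauge},
\begin{equation}\label{Pi}
\Pi_\mu=(1+\e^2\Pi^\circ_\mu S_\mu)^{-1}\Pi^\circ_\mu
\end{equation}
is a Poisson operator with the same Casimirs. As a series of pseudo-differential operators, $\Pi_\mu=-K_\mu^{-1}$, where
\begin{equation}\label{K}
K_\mu=\beta_\mu(p_*^\dagger,\p^{-1}p_*)-\e^2S_\mu .
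\end{equation}

Each coefficient of $K_\mu$ is a sum of principal parts at the points $v_i$. It is thus a rational function of $\mu$ vanishing at infinity. By \eqref{gram},
\[
\p\,\diag\Bigl(\frac{\mu-v_i}{\eta_i}\Bigr)K_\mu=1+R_\mu,
\]
where $R_\mu$ is bounded as $\mu\to\infty$ and has negative order at $\e=0$. Inverting by the geometric series, we find that the coefficients of $\Pi_\mu$ are rational in $\mu$, have poles at most at the $v_i$, and are $O(\mu)$ at infinity. The leading term of $\Pi_\mu$ is $\diag((v_i-\mu)/\eta_i)\,\p$.

\begin{lem}\label{reg}
The operator $\Pi_\mu$ has no pole at $\mu=v_i$. Near this point the determinant of $\kappa^{-1}$ times its symbol equals $4P_i^0(\mu)^2-\e^2\kappa^2$, up to an invertible factor.
\end{lem}
\begin{proof}
Fix $v^*\in M$ and work near $v=v^*$, $\mu=v_i^*$. We drop the index $i$ from $\al,P,Q,b,y,\ell$. Denote by $\beta^{\rm in}_\mu$ and $S^{\rm in}_\mu$ the same contour integrals as above, taken with $\mu$ inside $\Delta_i$. They are holomorphic in $\mu$.

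Since $P_*^\dagger\ell_*=\ell_*^\dagger P_*$ and $Q_*=(2y+\e\p)y_*$, formula \eqref{vir} gives
\[
P_*^\dagger\p^{-1}P_*-\frac{\e^2}4\ell_*^\dagger\p\,\ell_*=y_*^\dagger\p^{-1}y_*=Q_*^\dagger\mathcal D^{-1}Q_* .
\]
Moving $\mu$ across the contour, we obtain
\begin{equation}\label{Kin}
K_\mu=\la\al^\vee,\al^\vee\ra\,Q_*^\dagger\mathcal D^{-1}Q_*\big|_{\lm=\mu}+\gamma_\mu(p_*^\dagger,\p^{-1}p_*)-\e^2S^{\rm in}_\mu .
\end{equation}
Here
\[
\gamma_\mu(\phi,\psi)=\la b_\phi(\mu),b_\psi(\mu)\ra+\beta^{\rm in}_\mu(\phi,\psi)
\]
is defined on the integrals in $\cI$ whose component $b$ extends holomorphically to $\Delta_i$.

By Cauchy's theorem $\beta_\mu^{\rm in}$ vanishes on pairs with zero periods. So its rank is at most $2m$, and the rank of $\gamma_\mu$ is at most $2m+n-1=N-1$. Let $\phi_j$ be $\p_jp^0$ evaluated at $v^*$. For $j,l\ne i$ we have
\[
g_{jl}(\mu):=\gamma_\mu(\phi_j,\phi_l)=\frac{\eta_j\delta_{jl}}{\mu-v_j^*}-\la\al^\vee,\al^\vee\ra\,\p_jP^0(\mu)\,\p_lP^0(\mu),
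\]
and the last term is $O(\mu-v_i^*)$. Thus $g(\mu)$ is invertible near $v_i^*$. Consequently
\[
\gamma_\mu(\phi,\psi)=\sum_{j,l\ne i}(g^{-1})_{jl}\,\gamma_\mu(\phi,\phi_j)\,\gamma_\mu(\psi,\phi_l).
\]

Consider the $N$ functions $Q(\mu)$ and $\gamma_\mu(p-p^{\rm ref},\phi_j)$, $j\ne i$. They are holomorphic in $\mu$. At $\e=0$, $v=v^*$, $\mu=v_i^*$ their Jacobian is block triangular, with diagonal blocks $-a_i^2$ and $g$. Hence their linearization $\mathsf J$ is invertible as a series of differential operators. The first two terms of \eqref{Kin} add up to $-\hat\Pi^{-1}$, where
\[
\hat\Pi=-\mathsf J^{-1}\begin{pmatrix}\mathcal D/\la\al^\vee,\al^\vee\ra&0\\0&g(\mu)\,\p\end{pmatrix}(\mathsf J^\dagger)^{-1}.
\]
So $\Pi_\mu=(1+\e^2\hat\Pi S_\mu^{\rm in})^{-1}\hat\Pi$, which is holomorphic at $\mu=v_i$. The symbol is multiplicative, and the symbol of $\mathcal D$ is $\kappa(4(P^0)^2-\e^2\kappa^2)$. This gives the second assertion.
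\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
By Lemma \ref{reg} and Liouville's theorem, $\Pi_\mu=\Pi_2-\mu\Pi_1$. This is a semisimple Poisson pencil with canonical coordinates $v_i$ and $f^i=1/\eta_i$. The determinant in Lemma \ref{reg} vanishes at $\mu=v_i+\e^2\kappa^2/(4a_i^2)+\cdots$. Comparing with \eqref{root} and \eqref{eta}, we get
\[
c_i=\frac{\eta_i}{12a_i^2}=\frac1{48}\la\al_i^\vee,\al_i^\vee\ra .
\]

We next prove \eqref{lenard}. Take $\mu$ outside the discs. Since $\per\cI=\cA$, there is an integral $\Xi=\Lambda_jz^j+O(1/z)$, defined on the same domain as the elements of $\cI$, with zero periods and independent of $v$. By Proposition \ref{flows}, $w_*X_j=\p\,w(\Omega_j-\Xi)$. So \eqref{Pi} gives $X_j=\Pi_\mu\xi$ with
\[
\xi=\e^2S_\mu X_j-\beta_\mu(p_*^\dagger,\Omega_j)+\beta_\mu(p_*^\dagger,\Xi).
\]
The first two terms cancel. Indeed, \eqref{miura} and $X_j\ell_i=\p B_{ij}+B_{ij}\p\ell_i$ give
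\[
P_{i*}^\dagger(B_{ij}P_i)-\frac{\e^2}4\ell_{i*}^\dagger\p(X_j\ell_i)=\frac12Q_{i*}^\dagger B_{ij}.
\]
This function and $\la b_{i*}^\dagger,b_{ij}\ra$ are holomorphic in $\Delta_i$, so their contour integrals vanish. Thus $\xi=\delta\int\beta_\mu(p-p^{\rm ref},\Xi)\,dx$.

For $\phi\in\cI_1$ Cauchy's formula gives $\beta_\mu(\phi,\Xi)=-\la\phi,\Lambda_jz^j\ra_+(\mu)$, where $+$ denotes the polynomial part in $\lm$. By Lemma \ref{rank} the same equality holds on $\cI$ modulo the forms $w^a$, and these give Casimirs. Therefore
\[
X_j=(\Pi_2-\mu\Pi_1)\,\delta(\bar H_j+\mu\bar H_{j-h}+\mu^2\bar H_{j-2h}+\cdots),
\]
which implies \eqref{lenard}.

For uniqueness, suppose that a series of differential operators kills all $\delta\bar H_j$. A row of its lowest coefficient then gives a relation $\sum_{i,r}A_{ir}\,\p^r\p_ip^0=0$. It holds near $\lm=\infty$, and hence for all $\lm$. Take $A_{ir}\ne0$ with $r$ maximal. Its term has a pole of order $r+\frac12$ in $\zeta$ at $v_i$, and no other term does. This is a contradiction.

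It remains to prove (ii). The metric $\sum\eta_idv_i^2$ is flat, because $\Pi_1$ is Poisson. Applying (R2) to $\la\p_ip^0,dp^0\ra$, which has residues only at $v_i$ and $\infty$, we get $\eta_i=h^{-1}\p_i\bar\sh_1|_{\e=0}$. So the metric is Egorov. Put $e=\sum\p_i$ and $E=\sum v_i\p_i$. The normalized integrals $(e+\p_\lm)p^0$ and $(E+\lm\p_\lm-1/h)p^0$ have no poles, so they vanish. Hence $e(\eta_i)=0$ and $E(\eta_i)=(2/h-1)\eta_i$. A flat Egorov metric with these two properties defines a Frobenius structure with the stated data \cite[Lecture 3]{D96}. Its intersection form $\sum v_i\eta_i^{-1}\p_i\otimes\p_i$ is the leading term of $\Pi_2$.
\end{proof}

\section{Modulated solutions}\label{s7}

Near $v_i$, again dropping the index, put
\[
F=\exp\bigl(\tfrac\e2\ell_x\,e\bigr)\,P^{\al^\vee/2}\,C .
\]
From $\Ad C(\al^\vee)=e+f$ and $X_jP=(B_jP)_x$ we obtain, by a computation in $sl_2$,
\begin{equation}\label{model}
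F\,(\e X_j+\Omega_j^{[i]})\,F^{-1}=\e X_j+b_j+B_jf-\frac\e2B_{j,x}\al^\vee+\Bigl(B_jQ-\frac{\e^2}2B_{j,xx}\Bigr)e .
\end{equation}
The right hand side is holomorphic at $v_i$.

Let $F^0$ be the value of $F$ at $\e=0$. Since $a_i\ne0$, condition \eqref{fi} can be rewritten as $Y_0=\tilde\Phi_iF^0e^{\theta_i\al^\vee/2}$ with $\tilde\Phi_i$ holomorphic. The series
\[
V_i=\tilde\Phi_i\,F(F^0)^{-1}\,\tilde\Phi_i^{-1}=1+O(\e)
\]
is single valued and meromorphic near $v_i$. It is $\Gamma$-periodic in $\theta$, because $e^{\pi i\al^\vee}$ commutes with $F(F^0)^{-1}$.

There is a unique series $R=\exp\sum_{r\ge1}\e^rR_r(\lm)$ such that the $R_r$ are rational, vanish at infinity and have poles only at the $v_i$, and $RV_i^{-1}$ is holomorphic at $v_i$ for every $i$. Indeed, at the order $\e^r$ this condition prescribes the principal parts of $R_r$ in terms of the lower coefficients. The $R_r$ are differential polynomials in $v$ of degree $r$, with periodic coefficients holomorphic on $\cU$. Put $Y=RY_0$. Then
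\begin{equation}\label{Yloc}
Y=\hat\Phi_i\,F\,e^{\theta_i\al^\vee/2}\quad\text{near }v_i,
\end{equation}
where $\hat\Phi_i=RV_i^{-1}\tilde\Phi_i$ is holomorphic.

\begin{prop}\label{exist}
Let $D_j=\e X_j+\omega_j\cdot\p_\theta$, and define $L_j$ by
\[
D_j+L_j=Y(D_j+\Omega_j)Y^{-1}.
\]
Then $L_j\in\g[\lm]$ and $L_1=\Lambda+q$ with $q\in\mathfrak b$. The gauge invariants $U$ of $D_1+L_1$ satisfy \eqref{ds}.
\end{prop}
\begin{proof}
Conjugation by $e^{\theta_i\al_i^\vee/2}$ turns $D_j+\Omega_j$ into $D_j+\Omega_j^{[i]}$, and $F$ does not depend on $\theta$. So by \eqref{model} and \eqref{Yloc} the function $L_j$ is holomorphic at every $v_i$. It is therefore single valued and entire.

Since $R(\infty)=1$, the series $Y$ satisfies \eqref{finf}. Hence $L_j$ is a polynomial, and $L_j-Y\Lambda_jz^jY^{-1}$ has negative degree. For $j=1$ this shows that $L_1-\Lambda$ is a polynomial of degree at most $0$, that is, an element of $\mathfrak b$. The operators $D_j+\Omega_j$ commute by Proposition \ref{flows}. We conclude by (DS2).
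\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
Propositions \ref{flows} and \ref{exist} give (i), except for \eqref{aver}. Our $Y$ and the differential polynomial series of (DS1) differ by a periodic $T$-valued factor. So the two series $p$ differ by a $D$-derivative, and \eqref{aver} follows.

To prove (ii), let $(\tilde U,\tilde\omega_j,\tilde X_j)$ be another modulation. Suppose that for some $r\ge1$
\[
\tilde U-U=\e^r\dot U+\cdots,\qquad\tilde\omega_j-\omega_j=\e^r\dot\omega_j+\cdots,\qquad\e(\tilde X_j-X_j)=\e^r\dot X_j+\cdots .
\]
This is true for $r=1$. It suffices to remove the three dotted terms by a substitution of order $\e^r$.

Average the conservation laws $D_j\sh_l=D\varsigma_{jl}$ over $\mathbb T$, for both modulations. They become $X_j\overline{\sh_l[U]}=\p\,\overline{\varsigma_{jl}[U]}$ and the same with tildes. Subtracting, we get $\dot X_j(\bar\sh_l|_{\e=0})=0$ for all $l$. Thus $\dot X_jp^0=0$, and $\dot X_j=0$.

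Now take the coefficient of one monomial in $v_x,v_{xx},\dots$ in $\dot U$ and $\dot\omega_j$, and keep the same notation for it. The difference of the two systems \eqref{ds} at the order $\e^r$ says that $U^\tau=U_0+\tau\dot U$ solves \eqref{ds} over $\C[\tau]/(\tau^2)$, with
\[
D_j=\omega_j^\tau\cdot\p_\theta,\qquad\omega_j^\tau=\omega_j^0+\tau\dot\omega_j .
\]
Let $L_j^\tau$ be its Lax matrices in the canonical gauge.

An integral $f$ with zero periods and no finite poles has the form $\sum k_j\Omega_j^0$ with $\sum k_j\omega_j^0=0$. By \eqref{lax0} the corresponding element of $\fc$ is $\sum k_jL_j$. As the $\omega_j^0$ span $\cA$, the constants $k_j$ can be deformed so that $\sum k_j^\tau\omega_j^\tau=0$. Then the polynomial
\[
\sum k_j^\tau L_j^\tau=\sum k_j^\tau(D_j+L_j^\tau)
\]
commutes with all $D_l+L_l^\tau$. So Lemma \ref{frame} applies. It gives a frame with data $(\theta+\tau\dot\theta,\,v+\tau\dot v)$, where $\dot\theta$ and $\dot v$ are holomorphic in $(\theta,v)$ and periodic in $\theta$. By Lemma \ref{rigid},
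\[
\omega_j^0\cdot\p_\theta\dot v=0,\qquad\omega_j^0\cdot\p_\theta\dot\theta+\dot\omega_j=\dot v\cdot\p_v\omega_j^0,\qquad\dot U=(\dot\theta\cdot\p_\theta+\dot v\cdot\p_v)U_0 .
\]
The first equation shows that $\dot v$ does not depend on $\theta$. The second shows that $\dot\theta$ is affine in $\theta$; being periodic, it does not depend on $\theta$ either. Hence $\dot\omega_j=\dot v\cdot\p_v\omega_j^0$.

Collect the monomials again. The substitution $v\mapsto v+\e^r\dot v$, $\theta\mapsto\theta+\e^r\dot\theta$ changes $U$ and $\omega_j$ by $\e^r\dot U$ and $\e^r\dot\omega_j$ modulo $\e^{r+1}$. It does not change $\e X_j$ modulo $\e^{r+1}$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The Dubrovin--Zhang pencil of a semisimple Frobenius manifold is polynomial, and all its central invariants equal $1/24$ \cite{LWZ}. Now apply Theorem \ref{thB} and the classification theorem of \cite{DLZ06}.

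(ii) Take a generic constant $u$. Then $A=\Lambda+q$ belongs to $\fc$. The polynomial $\Disc A$ is the restriction of the discriminant of $\ft/W$ to a generic line in the direction of the invariant of degree $h$. It has degree $n$ and simple zeros. So $N=n$, $m=0$, $p^0$ is the diagonal form of $A$, and $a_i\ne0$.

The $v_i$ are functions of $U_0$, so $v\mapsto U$ is a Miura type transformation. It carries the Drinfeld--Sokolov pencil to a pair satisfying \eqref{lenard}. By uniqueness this pair is the pencil of Theorem \ref{thB}.

Finally, the factor of $\Disc A$ formed by the roots of a given length has degree in $\lm$ equal to the number of these roots divided by $h$. This is the number of simple roots of that length.
\end{proof}

\section{Exact solutions}\label{s8}

We prove Theorem \ref{thC}. Substitute $v(t;\e)$ into all the series above and truncate them; $G$-valued series are truncated in the exponent. Call a quantity {\it negligible} if it is $O(\e^k)$, together with any fixed number of derivatives in $t$ and $\lm$, where $k$ can be made arbitrarily large by truncating late enough. By hypothesis $\theta=\theta^0+S/\e$ stays within $O(\e)$ of $\mathbb T$ modulo $\Gamma$. So all coefficients are bounded, and each derivative costs at most one power of $\e$.

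\smallskip
{\it The outer function.} By Proposition \ref{flows} the form $\sum\Omega_jdt_j$ is closed. Its primitive $\Theta$ vanishing at $t=0$ is an integral with periods $S$. Outside small discs around the points $v_i^{[0]}(0)$ put
\[
\Psi_{\rm out}=Y(\theta^0+S/\e)\,e^{-\Theta/\e}.
\]
Even after truncation, its monodromy is exactly independent of $t$. By Proposition \ref{exist} the difference $-\e(\p_{t_j}\Psi_{\rm out})\Psi_{\rm out}^{-1}-L_j$ is negligible on compact sets.

Write $\Theta^{[i]}=\vartheta\al^\vee+\hat b$, where $\hat b$ is holomorphic in the $i$-th disc. By \eqref{Yloc}, up to a negligible left correction and a constant right factor,
\[
\Psi_{\rm out}=\hat\Phi_i\,Fe^{-\vartheta\al^\vee/\e}\,e^{-\hat b/\e}
\]
on the boundary of this disc. The $SL_2$-matrix $Fe^{-\vartheta\al^\vee/\e}$ has columns $(-\e\psi_x,\psi)^T$, where $\psi=\psi_\pm=(2P)^{-1/2}e^{\mp\vartheta/\e}$. These are formal solutions of
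\begin{equation}\label{scalar}
\e^2\psi_{xx}=Q\psi,\qquad\psi_{t_j}=B_j\psi_x-\tfrac12B_{j,x}\psi .
\end{equation}

\smallskip
{\it The inner function.} We use the reduction of \eqref{scalar} to the Airy equation, as in \cite{KT}. There is a series $\xi=\xi_0+\e^2\xi_1+\cdots$, holomorphic in a fixed neighbourhood of $t=0$, $\lm=v_i^{[0]}(0)$, such that $\xi_{0,x}\ne0$ and
\[
\xi\xi_x^2-\tfrac{\e^2}2\{\xi,x\}=Q ,
\]
where $\{\ ,\ \}$ is the Schwarzian derivative. Indeed, the leading term $Q^0$ of $Q$ has a simple zero in $x$, since $\p_xv_i^{[0]}\ne0$. We take $\xi_0=(\frac32\int\sqrt{Q^0}\,dx)^{2/3}$, integrating from this zero. In the coordinate $s=\xi_0$ each further term is found by inverting $2s\p_s+1$, which is bijective on holomorphic functions in a disc.

The variation $B_j\xi_x$ of $\xi$ changes the left hand side by $\frac12\mathcal DB_j=Q_{t_j}$. By the same bijectivity, $\xi_{t_j}=B_j\xi_x$. Hence $\psi=\xi_x^{-1/2}\mathsf a(\xi)$ formally satisfies \eqref{scalar} whenever $\e^2\mathsf a''=\xi\mathsf a$.

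Take two Airy solutions $\mathsf a$ and the truncated $\xi$. Let $\mathsf A$ be the matrix with the corresponding columns $(-\e\psi_x,\psi)^T$, normalized by $\det\mathsf A=1$. The function
\[
\Psi_{\rm in}=\hat\Phi_i\,\mathsf A\,e^{-\hat b/\e}
\]
is $G$-valued and holomorphic in the disc, which we choose small enough.

\smallskip
{\it Gluing.} For $t$ near $0$ the function $\xi_0$ does not vanish on the boundary circle. Cover the circle by three fixed arcs such that, on each of them, some basis of Airy solutions has the two standard asymptotic expansions. These expansions are formal solutions of \eqref{scalar} with the same leading logarithmic derivatives as $\psi_\pm$. The Riccati equation determines the logarithmic derivative in $x$, and then the second equation determines those in $t_j$. So the expansions differ from $\psi_\pm$ by factors independent of $t$. Truncating these factors, we obtain on the $a$-th arc a matrix $Z_a(\lm;\e)$ independent of $t$ such that
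\[
G_a=\Psi_{\rm in}Z_a\Psi_{\rm out}^{-1}=1+\text{negligible}.
\]

On an overlap of two arcs interpolate by $G_a\exp(\chi\log G_a^{-1}G_b)$, where $\chi(\lm)$ is a smooth cut-off. The logarithm commutes with conjugation by $\Psi_{\rm out}$, and the monodromy of $\Psi_{\rm out}$ is constant. So we obtain a smooth loop $\hat G=1+\text{negligible}$ on each circle, for which $\Psi_{\rm in}^{-1}\hat G\Psi_{\rm out}$ is independent of $t$.

Next solve $\hat R_{\rm out}=\hat R_{\rm in}\hat G$, where $\hat R_{\rm in}$ and $\hat R_{\rm out}$ are $G$-valued and holomorphic inside and outside the circles, and $\hat R_{\rm out}(\infty)=1$. The linearization of this problem at $\hat G=1$ is solved by the Cauchy integral. By the implicit function theorem in a H\"older space there is a solution $\hat R=1+\text{negligible}$, smooth in $t$.

Let $\Psi$ be equal to $\hat R_{\rm out}\Psi_{\rm out}$ outside the discs and to $\hat R_{\rm in}\Psi_{\rm in}$ inside them. Its jumps and its monodromy do not depend on $t$. Hence the matrices $\hat L_j=-\e\Psi_{t_j}\Psi^{-1}$ are entire in $\lm$, and the operators $\e\p_{t_j}+\hat L_j$ commute. At infinity $\Psi e^{\Theta/\e}$ satisfies \eqref{finf}. As in Proposition \ref{exist}, the $\hat L_j$ are therefore the Lax matrices of an exact solution of \eqref{ds}. Comparing on a large circle, we see that $\hat L_1-L_1$ is negligible. The same then holds for the difference of the gauge invariants, and the theorem is proved. \hfill$\square$

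\section{Conclusion}

The central invariants of a Drinfeld--Sokolov hierarchy do not change under averaging. Each of them belongs to a single branch point of the spectral curve, where it is fixed by the Virasoro bracket of one root. Opening gaps adds branch points and changes the Frobenius manifold, but the local model stays the same. This also explains why, in \cite{DLZ08}, the invariants split into two groups according to the lengths of the roots.

Our results concern smooth spectral curves with simple branching, and Theorem \ref{thC} is local in space and time. We have not studied the limits in which two branch points collide, where modulations with different numbers of phases must be matched. Nor have we treated the twisted and the generalized Drinfeld--Sokolov hierarchies, for which the conditions at $\lm=0$ and $\lm=\infty$ have to be changed.

\end{document}
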